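\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[headings]{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\w}{\omega}
\newcommand{\g}{\gamma}
\newcommand{\smat}[4]{\bigl(\begin{smallmatrix}{#1}&{#2}\\{#3}&{#4}\end{smallmatrix}\bigr)}

\begin{document}
\title{Counting locally principal series newforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

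\begin{abstract}
Fix a prime $p$ and an integer $N$ prime to $p$. We count the newforms of tame level $N$ whose local component at $p$ is a given principal series representation $\pi(\mu_1,\mu_2)$. If $\mu_1/\mu_2$ has large conductor, we prove that there are only finitely many such newforms, all weights taken together. The same holds, with finitely many exceptions up to twist, whenever $\mu_1/\mu_2$ is wildly ramified of conductor other than $4,8,9$. In all of these cases, exceptional or not, the number of forms of weight $k$ is eventually constant for each parity of $k$. The proof rests on a $p$-adic interpolation of newforms in which the slope grows with the weight.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

A newform $f$ of weight $k\ge2$ generates a unitary cuspidal representation of $\GL_2$, with a local component $\pi_{f,p}$ at each prime $p$. Given a tuple $\widehat\sigma=(\sigma_p)$ of local representations at the primes dividing the level, let $S_k(\widehat\sigma)$ be the span of the weight $k$ newforms of trivial character having these components. Knightly \cite{K} poses the problem of finding $\dim S_k(\widehat\sigma)$ for every tuple. When each $\sigma_p$ is supercuspidal, the trace formula applies. The dimension then grows linearly in $k$ \cite{KST}, and exact formulas are given in \cite{K} and \cite{KM}. The growth is also linear if only the inertial types are prescribed \cite{W}.

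A principal series representation has Plancherel measure zero, and no test function isolates it. For unramified $\sigma_p$, the analogous problem asks for the multiplicity of an eigenvalue of $T_p$, and the trace formula gives the bound $O(k/\log k)$ (\cite{Se}, \cite{MS}). Better bounds in each weight can be extracted from $p$-adic methods such as those of Fu \cite{F}, but they do not decide whether the count is zero.

One expects that a given principal series representation occurs in only finitely many non-CM newforms of a given level. Calegari and Sardari \cite{CS} proved this for the unramified representation with $a_p=0$, assuming that $p$ is odd and the weight is even. They use the fact that the local Galois representation is induced in that case. For other unramified representations, upper bounds for slopes such as those in \cite{LTXZ} exclude large weights under hypotheses on the residual representation. Neither method applies when the ratio of the inducing characters is wildly ramified. There the slopes are spread over the whole interval $[0,k-1]$ (\cite{WXZ}, \cite{LWX}).

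In this paper we prove the expected finiteness for almost all such representations, with no hypothesis on residual representations.

\subsection{Description of main results}

Fix a prime $p$ and an integer $N\ge1$ prime to $p$. Let $\sigma=\pi(\mu_1,\mu_2)$ be a principal series representation of $\GL_2(\Q_p)$, and let $p^r$, $r=r(\sigma)$, be the conductor of $\mu_1/\mu_2$. We call $\sigma$ {\bf deep} if
\begin{equation}\label{deep}
r\ge2\quad\text{and}\quad p^r\notin\{4,8,9\}.
\end{equation}
Let $H_k(N,\sigma)$ be the set of newforms $f$ of weight $k$ and any character, such that the level of $f$ has prime-to-$p$ part $N$ and $\pi_{f,p}\cong\sigma$.

\begin{theorem}\label{main}
Let $\sigma$ range over the deep principal series representations of $\GL_2(\Q_p)$.
\begin{enumerate}
\item For each $\sigma$, the number $|H_k(N,\sigma)|$ is constant for large even $k$, and constant for large odd $k$.
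\item There exists $r_0=r_0(N,p)$ such that $\bigcup_{k\ge2}H_k(N,\sigma)$ is finite whenever $r(\sigma)\ge r_0$.
\item Up to twisting by Dirichlet characters of $p$-power conductor, there are only finitely many $\sigma$ for which $\bigcup_{k\ge2}H_k(N,\sigma)$ is infinite.
\end{enumerate}
\end{theorem}

\noindent{\em Remarks:} 1. Some restriction on $\sigma$ is needed. Forms with complex multiplication by a field in which $p$ does not split give representations that occur infinitely often. For these, $\mu_1/\mu_2$ is quadratic, so $r\le 1$ or $p^r\in\{4,8\}$.
\vskip .1cm

2. We expect that there are no exceptions in (3), but we have not proved this. A given $\sigma$ can be shown not to be an exception by finding that it does not occur in suitable individual weights; see Proposition \ref{const}. The proof gives no bound for the last weight in which $\sigma$ occurs.
\vskip .2cm

A twist class contains only finitely many representations with trivial central character. So for the problem in \cite{K} we obtain the following. When $p\ge5$, the deep representations of $\PGL_2(\Q_p)$ are exactly the principal series representations of conductor at least $p^4$.

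\begin{corollary}\label{tuple}
There is a finite set $\mathcal E=\mathcal E(N,p)$ of representations of $\PGL_2(\Q_p)$ with the following property. If the level of $\widehat\sigma$ has prime-to-$p$ part $N$, and $\sigma_p$ is a deep principal series representation outside $\mathcal E$, then $S_k(\widehat\sigma)=0$ for all sufficiently large $k$.
\end{corollary}

We also obtain a counterpart of the theorem of Calegari and Sardari for ramified characters.

\begin{corollary}\label{ss}
Let $r\ge r_0(N,p)$. Among the newforms of level $Np^r$ whose character has conductor divisible by $p^r$, only finitely many have the property that $a_p/p^{(k-1)/2}$ is a root of unity, where $k\ge 2$ is the weight.
\end{corollary}

\subsection{Interpolation with growing slope}

After a twist, prescribing $\sigma$ amounts to prescribing $a_p=up^{(k-1)/2}$ for a fixed $u$. The slopes of these forms tend to infinity, so they do not lie in finitely many Coleman families. We interpolate instead in the direction $(k,a_p)\mapsto(k+2,pa_p)$.

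Fix an embedding $\Qbar\to\Qbar_p$, and let $v$ be the valuation with $v(p)=1$. Let $r$ satisfy \eqref{deep}. Let $\w$ be a Dirichlet character modulo $Np^r$ whose conductor is divisible by $p^r$, and define $e\in\{0,1\}$ by $\w(-1)=(-1)^e$. Choose a rational number $\rho$ with
\begin{equation}\label{rho}
0\le\rho<\frac{r-1}2-\frac1{p-1}.
\end{equation}
This is possible by \eqref{deep}. Let $A$ be the affinoid algebra, over a sufficiently large finite extension $L$ of $\Q_p$, of a region
\[\{(x,\beta)\,|\ v(x)\ge-\rho,\ \ \nu_1\le v(\beta)\le\nu_2\}\qquad(\nu_1\le\nu_2\text{ rational}).\]

\begin{theorem}\label{interp}
There is a finitely generated $A$-module $\cN$, with endomorphisms $\mathbf T_\ell$ for the primes $\ell\nmid Np$, having the following property. Let $(n,\beta)$ be a $\Qbar_p$-point of the region, where $n\ge0$ is an integer and $-n<v(\beta)<n+e+1$. Put $k=2n+2+e$. Then the fiber of $\cN$ at $(n,\beta)$ is isomorphic to the direct sum of two copies of
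\[\ker\bigl(U_p-p^n\beta\ \big|\ S_k(Np^r,\w)\bigr),\]
with $\mathbf T_\ell$ acting as $\ell^{-n}T_\ell$.
\end{theorem}

The module $\cN$ comes from group cohomology with coefficients in Laurent series on an annulus. Wan, Xiao and Zhang \cite{WXZ} showed that for such characters, on a definite quaternion algebra, $U_p$ is close to block triangular in the basis of powers $z^j$, $j\ge0$, with the $j$-th diagonal block scaled by $p^j$. We allow all $j\in\Z$, and let the weight enter through a power of the vector field $z\,d/dz$. Then $U_p$ is no longer compact, but $U_p-\beta$ still has a finitely generated cokernel. This is the content of \S\ref{laurent}.

Part (1) of Theorem \ref{main} follows as in Skolem's proof of the Skolem--Mahler--Lech theorem. For part (2), the key point is that the radius $p^\rho$ grows with $r$. If $\sigma$ occurred infinitely often, the normalized Hecke traces would form sequences of algebraic numbers of moderate height that are analytic on a very large $p$-adic disc. An argument in the style of P\'olya \cite{Po} and Ruzsa \cite{Ru} shows that they are constant, and this leads to a contradiction (\S\ref{large}). In \S\ref{small} we deduce (3) from (2) by analytic continuation along the spectral curve of $U_p$. Parts (2) and (3) use a finiteness theorem for Hecke algebras due to Pan and to Pa\v sk\=unas and Tung, which is stated as Theorem \ref{PPT}.

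\section{Notation and first reductions}\label{notation}

The letter $\ell$ always denotes a prime not dividing $Np$. We write $\w=\chi\psi$, where $\chi$ is a character modulo $N$ and $\psi$ is primitive modulo $p^r$. Weights $k$ attached to $\w$ are understood to satisfy $k\ge2$ and $k\equiv e\bmod 2$, and we write $k=2n+2+e$. For $u\ne0$, set
\[E_k(\w,u)=\ker\bigl(U_p-up^{(k-1)/2}\ \big|\ S_k(Np^r,\w)\bigr).\]
This space is zero unless $u$ is algebraic. We call $(\w,u)$ {\bf persistent} if $E_k(\w,u)\neq0$ for infinitely many $k$.

Since $\psi$ is primitive, $S_k(Np^r,\w)$ has a basis of forms $f(mz)$, where $f$ is a newform of level $N'p^r$ and $mN'|N$. Hence $U_p$ is semisimple. Its eigenvalues have complex absolute value $p^{(k-1)/2}$ \cite[Theorem 4.6.17]{Mi}. Each Eisenstein series of this level and character comes from a pair of characters of which exactly one is ramified at $p$. So the eigenvalues of $U_p$ on the Eisenstein subspace have valuation $0$ or $k-1$.

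For $f$ as above, $\pi_{f,p}=\pi(\mu_1,\mu_2)$, where $\mu_1$ is unramified, $\mu_1(p)=a_p(f)p^{-(k-1)/2}$, and $\mu_1\mu_2$ is the local component at $p$ of $\w$ \cite[Proposition 2.8]{LW}. Twisting by a Dirichlet character of $p$-power conductor preserves the tame level, and it allows us to assume that the character $\mu_1$ of $\sigma$ is unramified. Then $H_k(N,\sigma)$ is the union, over finitely many $\w$, of the sets of newforms of level $Np^r$ in $E_k(\w,u)$, where $u=\mu_1(p)$.

The dimension of $E_k(\w,u)$ is a sum over $N'|N$ of the numbers of such newforms of level $N'p^r$, each weighted by the number of divisors of $N/N'$. By induction on $N$, Theorem \ref{main} therefore follows from three assertions:
\begin{itemize}
\item $\dim E_k(\w,u)$ is constant for large $k$ (Proposition \ref{const});
\item no pair is persistent if $r\ge r_0(N,p)$ (Theorem \ref{larger});
\item for each $\w$, only finitely many pairs $(\w,u)$ are persistent (Theorem \ref{smallr}).
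\end{itemize}

A map of Banach $A$-modules is {\bf compact} if it is a norm limit of continuous $A$-linear maps, each with image in a finitely generated submodule. We write $S\equiv S'$ if $S-S'$ is compact. Compactness is preserved by composition with continuous $A$-linear maps.

\section{Cohomology with coefficients in Laurent series}\label{laurent}

\subsection{The coefficient modules}

We give $A$ its supremum valuation, also denoted $v$. Set
\[t=\frac{r-1}2,\qquad \epsilon=t-\rho-\frac1{p-1}>0,\]
and assume that $L$ contains the values of $\w$ and an element of valuation $t$. For $i=0,1$, let $M_i$ be the Banach $A$-algebra of Laurent series on the circle $v(z)=-t-i$. Thus $M_i$ consists of the series $\sum_{j\in\Z}F_jz^j$ with $F_j\in A$ and $v(F_j)-j(t+i)\to\infty$ as $|j|\to\infty$, and the minimum of these numbers is the valuation of the series. Suitable multiples of the $z^j$ form an orthonormal basis. Let $M=M_0\cap M_1$, with the larger of the two norms, and let $\iota_i:M\to M_i$ be the inclusions. Let $\Pi^+$ and $\Pi^-$ denote the projections onto the terms with $j\ge0$ and $j<0$ respectively.

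Let $\Gamma=\Gamma_0(Np^r)$. Let $\Delta$ be the monoid of integer matrices $\smat abcd$ of positive determinant with $Np^r|c$ and $(a,Np)=1$. For $\g=\smat abcd$ with $ad\ne0$, define
\[J_\g(z)=\frac{(az+b)(cz+d)}{z\det\g}=\frac{ad}{\det\g}\Bigl(1+\frac b{az}\Bigr)\Bigl(1+\frac{cz}d\Bigr).\]
This is the ratio of $dz/z$ to its pullback by $\g$, so $J_{\g\g'}(z)=J_\g(\g'z)J_{\g'}(z)$. We put
\begin{equation}\label{action}
(F|\g)(z)=\w(a)\,J_\g(z)^x\,(cz+d)^e\,F(\g z),
\end{equation}
where the power is defined by the binomial series. Explicitly,
\begin{equation}\label{mono}
z^j|\g=\w(a)\Bigl(\frac{ad}{\det\g}\Bigr)^x a^jd^{\,e-j}\,z^j\Bigl(1+\frac b{az}\Bigr)^{x+j}\Bigl(1+\frac{cz}d\Bigr)^{x+e-j}.
\end{equation}
In particular, for $\delta=\smat100p$ we have $(F|\delta)(z)=p^eF(z/p)$. This is an isomorphism $M_1\to M_0$ that commutes with $\Pi^\pm$.

\begin{lemma}\label{act}
\begin{enumerate}
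\item The elements of $\Delta$ with determinant prime to $p$ act on $M_0$, $M_1$ and $M$, and $\Gamma$ acts by isometries. The elements with $v(\det\g)=1$ map $M_1$ continuously to $M_0$. We have $(F|\g)|\g'=F|\g\g'$ whenever $v(\det\g\g')\le1$.
\item If the factor $\psi(a)$ is omitted from \eqref{action}, the action of $\Gamma$ on $M_0$ extends to $\Gamma^*=\Gamma_0(Np^{r-1})$.
\item On $M_0$ and on $M_1$, each $\g\in\Gamma$ commutes with $\Pi^\pm$ modulo compact maps.
\item There exists $\g_0\in\Gamma$ such that $\g_0-1$ is invertible on $M_0$, $M_1$ and $M$, with inverse a norm limit of polynomials in $\g_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case of (1) and (2), the three quantities
\[\frac{ad}{\det\g}-1=\frac{bc}{\det\g},\qquad\frac b{az},\qquad\frac{cz}d\]
have valuation at least $t$ on the circle where $F|\g$ is to be defined. For the last of them, this comes from $r-(t+1)=(r-1)-t=t$. (If $\g\in\Delta$ and $v(\det\g)=1$, then $v(d)=1$ since $r\ge2$.) If $v(y)\ge t$ and $j\in\Z$, then
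\begin{equation}\label{binom}
v\Bigl(\binom{x+j}{m}y^m\Bigr)\ge m\Bigl(t-\rho-\frac1{p-1}\Bigr)=m\epsilon .
\end{equation}
So the binomial series in \eqref{mono} converge, uniformly in $j$, to elements of norm $1$. On this range $(1+y)^x$ is multiplicative in $1+y$. Together with the cocycle relation for $J$, this gives (1) and (2).

For $\g\in\Gamma$, the $(j',j)$ entry of the matrix of $\g$ in the orthonormal basis has valuation at least $\epsilon|j-j'|$, by \eqref{mono} and \eqref{binom}. The commutator with $\Pi^+$ involves only the entries for which exactly one of $j,j'$ is negative. These entries tend to zero, which proves (3).

By strong approximation, we may choose $\g_0\in\Gamma$ with $a\equiv1\bmod N$ that is $p$-adically as close as we like to the diagonal matrix with entries $1+2p$ and $(1+2p)^{-1}$. The number $\zeta=\psi(1+2p)$ is a nontrivial root of unity of $p$-power order, and its order is at least $4$ if $p=2$. Hence $v(\zeta-1)<1$. By \eqref{mono}, the operator $\g_0-\zeta$ has norm at most $1/p$. So $\g_0-1=(\zeta-1)+(\g_0-\zeta)$ is inverted by a geometric series.
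\end{proof}

\subsection{Cohomology and Hecke operators}\label{coh}

For a right $\Q[\Gamma]$-module $X$, write $H(X)=H^1(\Gamma,X)$. We use this only when $\g_0-1$ is invertible on $X$. By Lemma \ref{act}(4), this condition holds for our modules, for their specializations at points of $A$, and for the closed submodules and quotients considered below.

The group $\Gamma$ is finitely generated and virtually free. So $H^2(\Gamma,X)=0$, and the augmentation ideal of $\Q[\Gamma]$ is a finitely generated projective module. Since also $X^\Gamma=0$, the functor $H$ is exact on the modules in question.

Fix $g$ generators of $\Gamma$, and identify a cocycle with its values on them. By projectivity, the cocycles are the image of an idempotent matrix over $\Q[\Gamma]$ acting on $X^g$. Each class contains a unique cocycle vanishing at $\g_0$, obtained from any cocycle $\phi$ in the class by subtracting the coboundary of $\phi(\g_0)|(\g_0-1)^{-1}$. Thus
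\begin{equation}\label{idem}
H(X)=\mathbf e(X^g)
\end{equation}
for an idempotent matrix $\mathbf e$, independent of $X$, whose entries are noncommutative polynomials in $(\g_0-1)^{-1}$ and elements of $\Gamma$. In particular $H(M_0)$, $H(M_1)$ and $H(M)$ are Banach $A$-modules.

The usual double coset operators give endomorphisms $\mathbf T_\ell$ of these three modules, commuting with $\iota_0$ and $\iota_1$. The double coset $\Gamma\delta\Gamma$ gives a map
\[U:H(M_1)\longrightarrow H(M_0).\]
It commutes with each $\mathbf T_\ell$. Indeed, $M_1\oplus M_0$ is a $\Delta$-module if we let an element act by zero wherever Lemma \ref{act}(1) does not define its action, and the Hecke ring of $(\Gamma,\Delta)$ is commutative. Similarly, $\Gamma\delta^{-1}\Gamma$ gives a map $W:H(M_0)\to H(M_1)$, where $\delta^{-1}$ acts as the inverse of $\delta$.

The next lemma is a form of the Atkin--Lehner relation for primitive characters.

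\begin{lemma}\label{AL}
We have $UW=p$ and $WU=p$.
\end{lemma}

\begin{proof}
Let $\Gamma'=\delta^{-1}\Gamma\delta$ and $\Gamma''=\Gamma\cap\Gamma'$. Then $\Gamma'$ is the subgroup of $\Gamma^*$ defined by $p|b$. Both $\Gamma$ and $\Gamma'$ have index $p$ in $\Gamma^*$, and both contain $\Gamma''$ with index $p$. On each of them, $\g\mapsto\psi(a)$ is a character, which we denote by $\psi$.

The map $\delta$ identifies $H(M_1)$ with $H^1(\Gamma',M_0)$. Under this identification, $U$ is restriction from $\Gamma'$ to $\Gamma''$ followed by corestriction to $\Gamma$, and $W$ is the corresponding map in the other direction. Write $M_0=X\otimes\psi$, where $X$ is the $\Gamma^*$-module of Lemma \ref{act}(2). Let $I$ and $I'$ be the representations of $\Gamma^*$ induced from $\psi$ on $\Gamma$ and on $\Gamma'$. By Shapiro's lemma, $W$ and $U$ are obtained by applying $H^1(\Gamma^*,X\otimes-)$ to the maps
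\[I\to I',\quad\xi\mapsto\sum_{\g'\in\Gamma''\backslash\Gamma'}\psi(\g')^{-1}\xi(\g'\,\cdot),
\qquad I'\to I,\quad\xi\mapsto\sum_{\g\in\Gamma''\backslash\Gamma}\psi(\g)^{-1}\xi(\g\,\cdot).\]

We claim that $I$ is absolutely irreducible. The cosets $\Gamma\backslash\Gamma^*$ are represented by $\smat10y1$, where $y=Np^{r-1}m$ and $m$ runs modulo $p$. We have
\[\begin{pmatrix}1&0\\y&1\end{pmatrix}\begin{pmatrix}1&1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-y&1\end{pmatrix}
=\begin{pmatrix}1-y&1\\-y^2&1+y\end{pmatrix}\in\Gamma .\]
So $\smat1101$ acts diagonally in the coset basis of $I$, with eigenvalues $\psi(1-y)$. These are distinct because $\psi$ is primitive. The lower unipotent matrices permute the eigenlines transitively, and the claim follows.

The composite $I\to I'\to I$ is therefore a scalar. To find it, apply the composite to the function $\xi$ supported on $\Gamma$ with $\xi(1)=1$, and evaluate at $1$. Only the trivial coset of $\g'$ contributes, and we get $[\Gamma:\Gamma'']=p$. Since $\dim I=\dim I'$, the other composite also equals $p$.
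\end{proof}

\subsection{Finite generation}

Define
\[\cD=U\iota_1-\beta\iota_0:H(M)\longrightarrow H(M_0),\qquad\cN=\coker\cD.\]
The operators $\mathbf T_\ell$ act on $\cN$.

\begin{proposition}\label{fg}
The $A$-module $\cN$ is finitely generated.
\end{proposition}

\begin{proof}
The projection $\Pi^+$ defines a continuous map $s_1:M_1\to M$, and $\Pi^-$ defines a continuous map $s_0:M_0\to M$. We have $\iota_1s_1=\Pi^+$ and $\iota_0s_0=\Pi^-$. The maps $\iota_0s_1$ and $\iota_1s_0$ are compact, since they are diagonal with entries of absolute value $p^{-|j|}$ or $0$ in the orthonormal bases. We let all of these maps act on $g$-tuples coordinatewise.

By Lemma \ref{act}(3), $\Pi^\pm$ commutes modulo compact maps with each element of $\Gamma$, and hence with $(\g_0-1)^{-1}$ and with $\mathbf e$. In terms of \eqref{idem}, $U$ is the restriction of a matrix whose entries are sums of products of these operators and $\delta$. So this matrix also commutes with $\Pi^\pm$ modulo compact maps.

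By Lemma \ref{AL}, $U$ has a continuous inverse. Define
\[R=\mathbf e\,(s_1U^{-1}-\beta^{-1}s_0):H(M_0)\longrightarrow H(M).\]
Since $\mathbf e$ commutes with $\iota_0$ and $\iota_1$, we find
\[\cD R\equiv U\mathbf e\,\Pi^+U^{-1}+\mathbf e\,\Pi^-\equiv\mathbf e\,\Pi^++\mathbf e\,\Pi^-=1.\]
Hence $\cD R=1+K_0+K_1$, where $\|K_1\|<1$ and the image of $K_0$ lies in a finitely generated submodule $Y$. It follows that
\[\cD R(1+K_1)^{-1}=1+K_0(1+K_1)^{-1}.\]
So every element of $H(M_0)$ is congruent to an element of $Y$ modulo the image of $\cD$.
\end{proof}

\subsection{The classical fibers: proof of Theorem \ref{interp}}

Let $(n,\beta)$ be as in the theorem, with maximal ideal $\mathfrak m\subset A$. By the open mapping theorem, the reductions of $M_0$, $M_1$ and $M$ modulo $\mathfrak m$ are the corresponding modules of Laurent series over $A/\mathfrak m$. By \eqref{idem}, $H$ commutes with this reduction, and so does the formation of cokernels. For the rest of the proof we therefore replace $A$ by the field $A/\mathfrak m$, so that $x=n$.

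Formula \eqref{mono} becomes
\[z^j|\g=\w(a)(\det\g)^{-n}z^{-n}(az+b)^{n+j}(cz+d)^{n+e-j}.\]
This shows that the series with all exponents at least $-n$ are preserved by the action, as are the series with all exponents at most $n+e$. The intersection of these two subspaces is
\[V=\operatorname{Span}\{z^j\,|\ -n\le j\le n+e\}\cong\operatorname{Sym}^{k-2}\otimes{\det}^{-n}\otimes\w .\]
We obtain an exact sequence
\[0\longrightarrow V\longrightarrow M\longrightarrow Q^+\oplus Q^-\longrightarrow0,\]
where $Q^+$ has the monomials $z^j$ with $j>n+e$ as a basis, and $Q^-$ those with $j<-n$. There are similar sequences for $M_0$ and $M_1$, with quotients $Q_i^\pm$. They are compatible with all of the operators above.

We claim that $\cD:H(Q^\pm)\to H(Q_0^\pm)$ is bijective. We give a cocycle $\phi$ the norm $\sup_\g\|\phi(\g)\|$, which is finite because $\Gamma$ is finitely generated and acts by isometries. We give cohomology the quotient norm. A double coset operator sends $\phi$ to a cocycle whose values are sums of translates of values of $\phi$ by elements of the double coset. So its norm is at most the norm of the action of any one such element.

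The map $\iota_0:Q^-\to Q^-_0$ is an isomorphism, and we use it to identify the two modules. Then $\iota_1$ followed by $\delta$ sends $z^j$ to $p^{e-j}z^j$, where $e-j\ge n+e+1$. Hence $\|U\iota_1\|\le p^{-(n+e+1)}<|\beta|$, and $\cD=U\iota_1-\beta$ is bijective.

Likewise, $\iota_1$ identifies $Q^+$ with $Q^+_1$. Here $\iota_0$ followed by $\delta^{-1}$ sends $z^j$ to $p^{j-e}z^j$, where $j-e\ge n+1$. The identities of Lemma \ref{AL} pass to quotients, since $H$ is exact. Therefore
\[\cD=U(1-\beta p^{-1}W\iota_0),\qquad\|\beta p^{-1}W\iota_0\|\le|\beta|\,p^{-n}<1,\]
and the claim follows.

By the snake lemma, the fiber of $\cN$ is the cokernel of $U-\beta$ on $H(V)$. Over $\Qbar_p$, the Eichler--Shimura isomorphism identifies $H(V)$ with the direct sum of two copies of $S_k(Np^r,\w)$ and the Eisenstein subspace. Because of the twist by ${\det}^{-n}$, the operators $U$ and $\mathbf T_\ell$ correspond to $p^{-n}U_p$ and $\ell^{-n}T_\ell$. Since $0<v(p^n\beta)<k-1$, the Eisenstein subspace contributes nothing to the cokernel. On cusp forms $U_p$ is semisimple, so the cokernel is isomorphic to the kernel. This completes the proof.\qed

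\section{The case of large conductor}\label{large}

\subsection{The dimension is eventually constant}

Let $A_0$ be the ring of analytic functions over $L$ on the disc $v(x)\ge-\rho$. It is a principal ideal domain.

\begin{proposition}\label{const}
Let $u\in\Qbar^*$. There is an integer $D=D(\w,u)\ge0$ such that
\[\dim E_k(\w,u)\ge D\qquad\text{whenever }k-1>2|v(u)|,\]
with equality for all but finitely many $k$. Furthermore, for each $\ell$ and each $i\ge1$ there exists $G\in A_0$ such that
\[\tr\bigl((\ell^{-n}T_\ell)^i\,\big|\,E_k(\w,u)\bigr)=G(n)\]
for all sufficiently large $k=2n+2+e$.
\end{proposition}

\noindent{\em Remark:} Thus $(\w,u)$ is persistent exactly when $D>0$. If $E_k(\w,u)=0$ for a single $k$ with $k-1>2|v(u)|$, then the pair is not persistent.

\begin{proof}
Enlarge $L$ to contain $\beta=up^{(e+1)/2}$, so that $p^n\beta=up^{(k-1)/2}$. The condition $-n<v(\beta)<n+e+1$ is equivalent to $k-1>2|v(u)|$. Specializing $\cN$ at this value of $\beta$ gives a finitely generated $A_0$-module, which is the direct sum of a free module and a torsion module. The torsion module has nonzero fiber at only finitely many points. By Theorem \ref{interp}, we may take $D$ to be half the rank, and $G$ to be half the trace of $\mathbf T_\ell^i$ on the quotient by the torsion submodule.
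\end{proof}

\subsection{Rigidity of Hecke eigenvalues}

\begin{proposition}\label{rigid}
Suppose that $D=D(\w,u)>0$ and $p^\rho>2\ell^D$. Then for large $k$, the characteristic polynomial of $\ell^{-n}T_\ell$ on $E_k(\w,u)$ is independent of $k$.
\end{proposition}

\begin{proof}
By Newton's identities, it suffices to show that for each $1\le i\le D$ the sequence
\[h_n=\tr\bigl((\ell^{-n}T_\ell)^i\,\big|\,E_k(\w,u)\bigr)\]
is eventually constant. Let $F$ be the number field generated by $u$, $\sqrt p$ and the values of $\w$. The space $E_k(\w,u)$ is defined over $F$. So $h_n\in F$, and $\ell^{in}h_n$ is an algebraic integer.

The embedding $\Qbar\to\Qbar_p$ in Proposition \ref{const} was arbitrary. We may therefore choose $n_0$ so that for each embedding $\tau:F\to\Qbar_p$ there is an analytic function $G_\tau$ on the disc $v(x)\ge-\rho$ with $\tau(h_n)=G_\tau(n)$ for all $n\ge n_0$. Consider the finite differences
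\[\nabla_m=\sum_{j=0}^m(-1)^{m-j}\binom mjh_{n_0+j}.\]
In what follows, $C$ denotes constants independent of $m$ and $n$.

The coefficient of $x^j$ in $G_\tau$ has valuation at least $j\rho-C$. The $m$-th difference of $x^j$ at $n_0$ is an integer, and it vanishes if $j<m$. Hence
\[v(\tau\nabla_m)\ge m\rho-C\qquad\text{for every }\tau.\]
On the other hand, the conjugates of a newform are newforms of the same weight. By Deligne's bound, every conjugate in $\C$ of an eigenvalue of $\ell^{-n}T_\ell$ has absolute value at most $2\ell^{(e+1)/2}$. So all conjugates of $h_n$ are bounded by $C$, and those of $\nabla_m$ are bounded by $C2^m$.

Now $y_m=\ell^{i(n_0+m)}\nabla_m$ is an algebraic integer in $F$. If it is nonzero, the two estimates give
\[p^{(m\rho-C)[F:\Q]}\le|N_{F/\Q}(y_m)|\le\bigl(C(2\ell^i)^m\bigr)^{[F:\Q]}.\]
Since $p^\rho>2\ell^i$, this fails for large $m$. Thus $\nabla_m=0$ for large $m$. By Newton's interpolation formula, $h_n$ is a polynomial in $n$ for $n\ge n_0$. Being bounded in $\C$, it is constant.
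\end{proof}

\subsection{Two uniform bounds}

Let $\T$ be the completed Hecke algebra over $\Z_p$ acting on the completed cohomology of the modular curves of tame level $\Gamma_1(N)$. It is topologically generated by the operators $T_\ell$ and $S_\ell^{\pm1}$, and it carries a two-dimensional pseudo-representation of $G_\Q$ whose trace and determinant at Frobenius are given by these operators in the usual way. Suppose $f$ is a newform of weight at least $2$ and tame level dividing $N$, with $p$-adic Galois representation $\varrho_f$. Then every Tate twist of $\varrho_f$ comes from a continuous homomorphism $\T\to\Qbar_p$.

We use the following consequence of local-global compatibility for completed cohomology.

\begin{theorem}[{Pan \cite[\S6.3]{Pa}, Pa\v sk\=unas--Tung \cite[Theorem 1.3 and \S7]{PT}}]\label{PPT}
The ring $\T$ is a finite product of complete noetherian local rings with finite residue fields. Each factor is finitely generated as a module over the universal deformation ring of the restriction to $G_{\Q_p}$ of its residual pseudo-representation.
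\end{theorem}

\noindent{\em Remark:} It is enough to have this with the central character fixed. Twisting by characters of $\operatorname{Gal}(\Q(\mu_{p^\infty})/\Q)$ reduces everything below to finitely many central characters.

\begin{lemma}\label{unif}
There exist a finite set $\Sigma$ of primes not dividing $Np$ and an integer $D_0$, both depending only on $N$ and $p$, with the following properties.
\begin{enumerate}
\item A continuous homomorphism $\T\to\Qbar_p$ is determined by its values on $T_\ell$ and $S_\ell$ for $\ell\in\Sigma$.
\item $D(\w,u)\le D_0$ for all $r$, $\w$ and $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak r$ be the Jacobson radical of $\T$. The ring $\T/\mathfrak r^2$ is finite, so it is generated by finitely many of the $T_\ell$ and $S_\ell^{\pm1}$. These then generate $\T$ topologically, which proves (1).

By Theorem \ref{PPT}, there is a bound $D_1=D_1(N,p)$ for the number of continuous homomorphisms $\T\to\Qbar_p$ that induce any one pseudo-representation of $G_{\Q_p}$. Take $k-1>2|v(u)|$. The newforms $f$ that contribute to $E_k(\w,u)$ all have the same component $\pi_{f,p}$. By Saito \cite{Sa}, the restrictions $\varrho_f|_{G_{\Q_p}}$ are potentially crystalline with the same Hodge--Tate weights and the same Weil--Deligne representation. The latter is a sum of two distinct characters, and both Frobenius slopes lie strictly between $0$ and $k-1$.

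Weak admissibility therefore forces the Hodge line to differ from both eigenlines. The automorphisms of the Weil--Deligne representation permute the remaining lines transitively. So the representations $\varrho_f|_{G_{\Q_p}}$ are all isomorphic, and there are at most $D_1$ such $f$. Each of them contributes at most $N$ to the dimension. Hence (2) holds with $D_0=ND_1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(2)}

\begin{theorem}\label{larger}
Let $\ell_0=\max\Sigma$, and let $r_0\ge4$ be an integer with $p^{(r_0-4)/2}>2\ell_0^{D_0}$. If $r\ge r_0$, then no pair $(\w,u)$ is persistent.
\end{theorem}

\begin{proof}
The number $\rho=(r-4)/2$ satisfies \eqref{rho}. Suppose that $(\w,u)$ is persistent, so that $0<D\le D_0$. For each large $n$, choose a newform $f_n$ contributing to $E_{2n+2+e}(\w,u)$. By Proposition \ref{rigid}, the tuples
\[\bigl(\ell^{-n}a_\ell(f_n)\bigr)_{\ell\in\Sigma}\]
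lie in a finite set. So two of them coincide, say for $n\ne n'$.

The Tate twist $\varrho_{f_n}(-n)$ has trace $\ell^{-n}a_\ell(f_n)$ and determinant $\w(\ell)\ell^{e+1}$ at an arithmetic Frobenius at $\ell$. By Lemma \ref{unif}(1), it follows that $\varrho_{f_n}(-n)\cong\varrho_{f_{n'}}(-n')$. This is impossible, because the two Hodge--Tate weights differ by $2n+e+1$ for the first representation and by $2n'+e+1$ for the second.
\end{proof}

\section{The case of small conductor}\label{small}

\subsection{The spectral curve}

Let $\mathcal W$ be the rigid space of characters of $\Z_p^*$. It is a finite union of open discs. We write $\kappa_k$ for the character $y\mapsto y^k$. Assume that $N\ge5$, and let $P(\kappa,X)$ be the characteristic series of $U_p$ on overconvergent modular forms of weight $\kappa$ and tame level $\Gamma_1(N)$. It is analytic on $\mathcal W\times\mathbf A^1$ (\cite{C1}, \cite{Bu}). Define
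\[\mathcal Z=\{(\kappa,\alpha)\in\mathcal W\times\mathbf G_m\,|\ P(\kappa,\alpha^{-1})=0\}.\]
We need two standard facts.
\begin{enumerate}
\item[(a)] Let $\psi$ be primitive modulo $p^r$, and let $k\ge 2$. If $\alpha$ is an eigenvalue of $U_p$ on $S_k(Np^r,\chi\psi)$, then $(\kappa_k\psi,\alpha)\in\mathcal Z$. Conversely, if $(\kappa_k\psi,\alpha)\in\mathcal Z$ and $v(\alpha)<k-1$, then $\alpha$ is an eigenvalue of $U_p$ on $M_k(Np^r,\chi\psi)$ for some $\chi$ \cite{C2}.
\item[(b)] Each irreducible component of $\mathcal Z$ is the zero locus of a series $1+\sum_{i\ge1}q_i(\kappa)\alpha^{-i}$, entire in $\alpha^{-1}$, over a connected component of $\mathcal W$ (\cite[\S1.3]{CM}, \cite[\S4.2]{Co}). In particular, its image contains every point of that component of $\mathcal W$ outside the zero set of a nonzero analytic function.
\end{enumerate}

\subsection{Proof of Theorem \ref{main}(3)}

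\begin{theorem}\label{smallr}
For each $\w$, there are only finitely many $u$ such that $(\w,u)$ is persistent.
\end{theorem}

\begin{proof}
Persistence is preserved when $N$ is replaced by a multiple prime to $p$, so we may assume that $N\ge5$. Suppose there are infinitely many such $u$. Complex conjugation of newforms carries a persistent pair $(\w,u)$ to the persistent pair $(\overline\w,u^{-1})$. We may therefore assume that infinitely many of them satisfy $v(u)\le0$, and we consider only these.

For each $u$, let $k(u)$ be the least weight attached to $\w$ with $k(u)-1>2|v(u)|$. Set
\[\alpha_u=up^{(k(u)-1)/2},\qquad y_u=(\kappa_{k(u)}\psi,\alpha_u).\]
Then $0<v(\alpha_u)\le1$. So the $y_u$ are infinitely many distinct points lying in one affinoid subdomain $\Omega$ of $\mathcal W\times\mathbf G_m$. Consider the automorphism
\[\Phi(\kappa,\alpha)=(\kappa\kappa_2,p\alpha)\]
of $\mathcal W\times\mathbf G_m$. By the inequality in Proposition \ref{const} and fact (a), we have $\Phi^m(y_u)\in\mathcal Z$ for all $u$ and all $m\ge0$.

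The affinoid curve $\mathcal Z\cap\Omega$ has finitely many irreducible components, so one of them contains infinitely many of the $y_u$. For each $m$, the function defining $\Phi^{-m}(\mathcal Z)$ has infinitely many zeros on this component, and hence vanishes on it. It then vanishes on an irreducible component $\mathcal Y$ of $\mathcal Z$ containing it, which we choose independently of $m$. Thus
\[\Phi^m(\mathcal Y)\subset\mathcal Z\qquad\text{for all }m\ge0.\]

Choose a primitive character $\psi'$ modulo $p^{r'}$ with $r'\ge r_0(N,p)$. Infinitely many of the weights $\kappa_k\psi'$, $k\ge2$, lie in the component of $\mathcal W$ below $\mathcal Y$, and they lie in an affinoid subdisc. By (b), $\mathcal Y$ contains a point $(\kappa_k\psi',\alpha)$. Then $(\kappa_{k+2m}\psi',p^m\alpha)\in\mathcal Z$ for all $m\ge0$.

For large $m$ we have $0<v(p^m\alpha)<k+2m-1$. By (a), $p^m\alpha$ is then an eigenvalue of $U_p$ on classical forms of weight $k+2m$ and character $\chi_m\psi'$, for some $\chi_m$. Its valuation shows that it belongs to a cusp form. Some character $\chi$ occurs as $\chi_m$ for infinitely many $m$. Hence the pair $(\chi\psi',\alpha p^{-(k-1)/2})$ is persistent, contradicting Theorem \ref{larger}.
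\end{proof}

In view of \S\ref{notation}, this completes the proof of Theorem \ref{main} and Corollary \ref{tuple}.

\subsection{Roots of unity: proof of Corollary \ref{ss}}

Fix $\w$. Take $\rho=0$ and $\nu_1=\nu_2=(e+1)/2$ in Theorem \ref{interp}. The fiber of $\cN$ at $(n,\beta)$ is then nonzero exactly when $p^n\beta$ is an eigenvalue of $U_p$ in weight $k=2n+2+e$, and these are the eigenvalues of valuation $(k-1)/2$. Some fiber is zero and $A$ is a domain, so $\cN$ is annihilated by a nonzero function $G(x,\beta)$.

After dividing $G$ by finitely many factors $x-x_0$, we obtain $G_1\in A$ such that $G_1(x_0,\cdot)\ne0$ for every $x_0\in\Z_p$. The number of zeros of $G_1(x_0,\cdot)$ on the circle $v(\beta)=\nu_1$, counted with multiplicity, is a locally constant function of $x_0\in\Z_p$. So it is bounded. Consequently, the number of distinct eigenvalues of $U_p$ on $S_k(Np^r,\w)$ with valuation $(k-1)/2$ is bounded independently of $k$.

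Suppose that $u$ is a root of unity and $up^{(k-1)/2}$ is an eigenvalue. Its conjugates over the field generated by $\sqrt p$ and the values of $\w$ are eigenvalues of the same valuation. Hence $u$ has bounded degree, and lies in a finite set. By Theorem \ref{larger}, each of these finitely many $u$ occurs in only finitely many weights.\qed

\end{document}
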